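\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\bh}{\mathbf h}
\newcommand{\eps}{\varepsilon}

\title[A power saving in the prime geodesic theorem]{A power saving in the prime geodesic theorem for closed hyperbolic manifolds of dimension at least three}
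\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
We prove that the classical error term in the prime geodesic theorem can be lowered by a power for every closed orientable hyperbolic manifold of dimension $n\ge3$, arithmetic or not. The saving in the exponent depends only on $n$. In dimension three, this improves the exponent $5/3$ of DeGeorge and Sarnak, which had been lowered only for certain arithmetic groups.

The proof gives cancellation in the spectral exponential sum at the frequency where Weyl's law and the count of closed geodesics give the same bound. It rests on an incidence estimate for the level sets of the trace. We also obtain new upper bounds for gaps and multiplicities in the length spectrum.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma<\Isom^+(\HH^n)$ be a torsion-free cocompact lattice, and put $d=n-1$. For $\gamma\in\Gamma\setminus\{1\}$, let $\ell(\gamma)$ be the translation length of $\gamma$, and let $\ell_0(\gamma)$ be the length of the underlying primitive closed geodesic. Write the Laplace eigenvalues of $\Gamma\backslash\HH^n$ as $s_j(d-s_j)=d^2/4+t_j^2$, where either $s_j\in(d/2,d]$ or $t_j\ge0$. Set
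$$
\Psi_\Gamma(x)=\sum_{[\gamma]:\ e^{\ell(\gamma)}\le x}\ell_0(\gamma),
\qquad
E_\Gamma(x)=\Psi_\Gamma(x)-\sum_{d/2<s_j\le d}\frac{x^{s_j}}{s_j},
$$
where $[\gamma]$ runs over the nontrivial conjugacy classes. The classical \emph{prime geodesic theorem} states that
\begin{equation}\label{eq:classical}
E_\Gamma(x)=O_\Gamma\bigl(x^{d-\frac d{2n}}\bigr).
\end{equation}

\begin{theorem}\label{thm:main}
For every $n\ge3$ there is $\eta=\eta(n)>0$ such that every torsion-free cocompact lattice $\Gamma<\Isom^+(\HH^n)$ satisfies
$$
E_\Gamma(x)=O_\Gamma\bigl(x^{d-\frac d{2n}-\eta}\bigr).
$$
In particular, $E_\Gamma(x)=O_\Gamma(x^{5/3-\eta})$ for every closed orientable hyperbolic three-manifold, with an absolute constant $\eta>0$.
\end{theorem}

The constant $\eta$ is effective but very small, and we have not computed it.

For surfaces, the exponent in \eqref{eq:classical} is $3/4$ and goes back to Selberg and Huber \cite{Huber}; see also Randol \cite{Randol}. Higher dimensions were treated by DeGeorge \cite{DeGeorge} and Gangolli \cite{Gangolli} in 1977. Sarnak \cite{Sarnak} obtained the exponent $5/3+\eps$ for lattices in $\PSL_2(\C)$, allowing cusps.

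Iwaniec \cite{Iwaniec} was the first to go below the classical exponent, for the group $\PSL_2(\Z)$. His bound was sharpened by Luo and Sarnak \cite{LS} and by Soundararajan and Young \cite{SY}, among others. Koyama \cite{Koyama98} treated unit groups of quaternion algebras over $\Q$. For congruence subgroups, see Cherubini--Wu--Z\'abr\'adi \cite{CWZ} and the recent work of Acosta Reche \cite{AR}.

In dimension three, Koyama \cite{Koyama01} gave a conditional improvement for $\PSL_2(\Z[i])$. Balkanova, Chatzakos, Cherubini, Frolenkov, and Laaksonen \cite{BCCFL} proved the exponent $13/8+\eps$ for this group unconditionally, and it has since been lowered further; see, for example, \cite{BBCL}. For general lattices, better bounds are known on average. The paper \cite{BCCFL} contains a mean square estimate, and Chatzakos and Dimakis \cite{CD} study the related lattice point problem in $\HH^2$ for almost all pairs of centers. To our knowledge, the exponent in \eqref{eq:classical} had not been lowered for any nonarithmetic lattice.

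The known pointwise improvements rest on Kloosterman sums or on class number formulas, and so ultimately on the fact that the traces lie in a discrete ring. Bogachev \cite{Bogachev} recently showed how special this situation is. A lattice in $\PSL_2(\R)$ or $\PSL_2(\C)$ has uniformly separated traces only if it is derived from a quaternion algebra. For every other lattice, the differences of traces are dense. Our proof needs no information about individual traces and uses only that $\Gamma$ is discrete and cocompact.

Theorem~\ref{thm:main} follows from an estimate for the Laplace spectrum. For a smooth function $w$ supported in $[1,2]$, put
$$
S_w(T,L)=\sum_{t_j>0}w(t_j/T)\,e^{it_jL}.
$$
Weyl's law gives $S_w(T,L)=O(T^n)$. The bound \eqref{eq:classical} comes from using this estimate at $T^{2n}=e^{dL}$.

\begin{theorem}\label{thm:spectral}
For every $n\ge3$ there is $\eta_0=\eta_0(n)>0$ such that, for every $\Gamma$ as above and every $T\ge2$,
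$$
S_w(T,L)=O\bigl(T^{n-\eta_0}\bigr)
\qquad\text{whenever}\quad T^{2n-\eta_0}\le e^{dL}\le T^{2n+\eta_0}.
$$
The implied constant depends only on $\Gamma$ and on bounds for finitely many derivatives of $w$.
\end{theorem}

The smallest gaps in the length spectrum are studied in \cite{Bogachev} and by Dolgopyat and Jakobson \cite{DJ}. Theorem~\ref{thm:main} gives information on the largest ones.

\begin{corollary}\label{cor:gaps}
Let $n$, $\eta$ and $\Gamma$ be as in Theorem~\ref{thm:main}, and put $\beta=\frac d{2n}+\frac\eta2$.
\begin{enumerate}
\item Uniformly for $e^{-\beta L}\le\Delta\le1$, the number of oriented primitive closed geodesics with length in $(L,L+\Delta]$ is asymptotic to $\int_L^{L+\Delta}u^{-1}e^{(n-1)u}\,du$ as $L\to\infty$.
\item Consecutive lengths $\ell<\ell'$ satisfy $\ell'-\ell=O_\Gamma(e^{-\beta\ell})$, and the multiplicity of $\ell$ is $O_\Gamma(e^{(d-\beta)\ell})$.
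\item If $n=3$, so that $\Gamma<\PSL_2(\C)$, then for all large $R$ the annulus $R\le|z|\le R+R^{1/3-\eta/2}$ contains a trace of $\Gamma$.
\end{enumerate}
\end{corollary}

Let us describe the proof of Theorem~\ref{thm:spectral}. We cut a closed geodesic into a long piece $g$ and a short piece $h$. Since $\tr(gh)$ is linear in $g$, and $g$ is close to a matrix of rank one, the length of $gh$ depends on $g$ only through a point of $\R^{2n-1}$, up to a negligible error. The condition $\ell(gh)=L$ says that this point lies on a hypersurface attached to $h$. We choose the length of $h$ so that a typical cube of side $1/T$ meets about $\lambda=T^\tau$ hypersurfaces, with $\tau$ small. The points then occupy a proportion $1/\lambda$ of the cubes, and a second moment estimate recovers exactly the bound $O(T^n)$.

The saving comes from a fourth moment. For $n\ge3$, four hypersurfaces in $\R^{2n-1}$ usually meet transversally, and such quadruples make a negligible contribution. We show that nearly tangent quadruples are rare. This uses two facts: the Hessian of the defining function is a quadratic function of its gradient, and most elements of $\Gamma$ are well spaced in Cartan coordinates.

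Several of these ideas come from elsewhere. Factoring group elements to obtain a bilinear form is the starting point of Bourgain and Kontorovich \cite{BK}, and nonlinearity of the length cocycle as a source of cancellation goes back to Dolgopyat \cite{Dolgopyat}. The second moment bound is the analogue of Falconer's distance estimate \cite{Falconer}, which is sharp for general hypersurfaces \cite{IS}. We also borrow the use of fourth moments from C\'ordoba \cite{Cordoba}, the counting of tangencies from Wolff \cite{Wolff}, the removal of a small bad part from Guth--Iosevich--Ou--Wang \cite{GIOW}, and the spacing hypothesis from Guth--Solomon--Wang \cite{GSW}. No result of these papers is used in the proof.

\begin{remark}
The argument does not apply to surfaces. For $n=2$ the hypersurfaces lie in $\R^3$, where four of them are never transversal. We do not know how to lower the exponent $3/4$ for a general Fuchsian lattice.
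\end{remark}

\subsection*{Organization of the paper} Section~\ref{sec:prelim} recalls the trace formula and proves a spacing lemma for elements of $\Gamma$. Section~\ref{sec:incidence} contains the incidence estimate. Theorems~\ref{thm:spectral} and~\ref{thm:main} are proved in Section~\ref{sec:proof}, and Corollary~\ref{cor:gaps} in Section~\ref{sec:gaps}.

\section{Preliminaries}\label{sec:prelim}

From now on $n\ge3$, so that $d\ge2$, and we put
$$
D=2d+1=2n-1\ge5.
$$
We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ if $A\ll B\ll A$. Implied constants may depend on $\Gamma$, while exponents depend only on $n$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

\subsection{The trace formula}

Put $\widehat\psi(t)=\int\psi(u)e^{itu}\,du$. For an even function $\psi\in C_c^\infty(\R)$, the Selberg trace formula \cite{Gangolli,Wallach} states that
\begin{equation}\label{eq:selberg}
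\sum_j\widehat\psi(t_j)=\vol(\Gamma\backslash\HH^n)\int_0^\infty\widehat\psi(t)\mu_n(t)\,dt
+\sum_{[\gamma]}\frac{\ell_0(\gamma)\,e^{-d\ell(\gamma)/2}}{\det(1-e^{-\ell(\gamma)}m_\gamma)}\,\psi(\ell(\gamma)).
\end{equation}
Here the first sum includes the finitely many imaginary $t_j$, and $m_\gamma\in\mathrm{SO}(d)$ is the holonomy of $\gamma$. The density $\mu_n$ is a polynomial of degree $d$, multiplied by $\tanh\pi t$ if $n$ is even. Integration by parts shows that $\int w(t/T)e^{itL}\mu_n(t)\,dt$ is negligible for $L\ge1$. We also use the standard bounds $\#\{j\mid 0\le t_j\le T\}\ll T^n$ and $\Psi_\Gamma(x)\ll x^d$.

\begin{lemma}\label{lem:explicit}
For every $A>0$ there is a family $\mathcal W$ of functions supported in $[1,2]$, bounded in every $C^k$ norm, such that for large $x$ and $2\le T_1\le x$,
$$
E_\Gamma(x)\ll\frac{x^d}{T_1}+x^{d/2}\log x
+x^{d/2}\sum_{T}\frac{\sup|S_w(T,L)|}{T(1+T/T_1)^A}.
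$$
Here $T=1,\sqrt2,2,\ldots$, and the supremum is over $w\in\mathcal W$ and $|L-\log x|\le1$.
\end{lemma}

\begin{proof}
Choose an even function $\omega\ge0$ in $C_c^\infty(-1,1)$ with integral one. Let $\psi$ be the convolution of $2\cosh(du/2)\mathbf 1_{[-L,L]}(u)$ with $T_1\omega(T_1u)$. Then
$$
\widehat\psi(t)=\widehat\omega(t/T_1)\sum_\pm\frac{2\sinh((d/2\pm it)L)}{d/2\pm it}.
$$
The determinant in \eqref{eq:selberg} is $1+O(e^{-\ell(\gamma)})$. Hence, up to $O(x^d/T_1)$, the sum over $[\gamma]$ lies between $\Psi_\Gamma(e^{L-1/T_1})$ and $\Psi_\Gamma(e^{L+1/T_1})$.

Take $L=\log x\pm1/T_1$. An eigenvalue with $s_j>d/2$ contributes $x^{s_j}/s_j+O(x^d/T_1+x^{d/2}\log x)$. For real $t$, the terms of $\widehat\psi$ containing $e^{-dL/2}$ contribute $O(x^{-d/2}T_1^d)=O(x^{d/2})$ in total, and so does the range $t\le2$. Split the rest by a smooth partition of unity subordinate to the intervals $[T,2T]$. The integral in \eqref{eq:selberg} then contributes $O(x^{d/2})$, and the eigenvalues give the stated sum.
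\end{proof}

Taking $T_1=x^{d/(2n)}$ and using $S_w\ll T^n$ gives \eqref{eq:classical}.

\subsection{Cartan coordinates}

We use the hyperboloid model, with the form $\langle(x_0,x),(y_0,y)\rangle=x_0y_0-x\cdot y$ and the base point $o=(1,0)$. For an isometry $g$ not fixing $o$, let $|g|$ be the distance from $o$ to $go$. Let $g^+,g^-\in S^d$ be the directions of $go$ and $g^{-1}o$ seen from $o$. For $\xi\in S^d$ put $\tilde\xi=(1,\xi)/\sqrt2$, so that $\langle\tilde\xi,\tilde\xi'\rangle=|\xi-\xi'|^2/4$. The Cartan decomposition gives the matrix estimate
\begin{equation}\label{eq:rankone}
g=e^{|g|}\,\langle\tilde g^-,\,\cdot\,\rangle\,\tilde g^++O(1).
\end{equation}
If $|g|$ and $|h|$ are large, then $|gh|=|g|+|h|+O(1)$ holds if and only if $|g^--h^+|\gg1$. In this case hyperbolic trigonometry gives
\begin{equation}\label{eq:cosine}
\begin{gathered}
|gh|=|g|+|h|+\log\bigl(|g^--h^+|^2/4\bigr)+O\bigl(e^{-|g|}+e^{-|h|}\bigr),\\
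|(gh)^+-g^+|\ll e^{-|g|}.
\end{gathered}
\end{equation}

We write $\Gamma_R$ for the set of $g\in\Gamma$ with $|g|=R+O(1)$, where the implied constant is fixed in each use. Since the orbit $\Gamma o$ is uniformly discrete, comparison of volumes gives
\begin{equation}\label{eq:shadow}
\#\{g\in\Gamma_R\mid |g^+-\xi|\le\vartheta\}\ll1+(\vartheta e^R)^d
\qquad(\xi\in S^d,\ \vartheta>0).
\end{equation}
The same bound holds with $g^-$ in place of $g^+$.

\subsection{Spacing of lattice elements}

The \emph{Cartan coordinates} of $g$ are $(g^+,g^-,|g|)$. They range over a space of dimension $D$. The next lemma says that close pairs are no more frequent than for random points.

\begin{lemma}\label{lem:spacing}
Suppose that $\delta$ and $e^{-R/2}/\delta$ are sufficiently small. For $g\in\Gamma_R$, let $\nu(g)$ be the number of $g'\in\Gamma_R$ whose Cartan coordinates are within $\delta$ of those of $g$. There is a constant $C_1$, independent of $R$ and $\delta$, such that
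$$
\sum_{g\in\Gamma_R}\max\{\nu(g)-C_1,0\}\ll e^{2dR}\delta^{D}.
$$
\end{lemma}

\begin{proof}
Put $R_1=\log(1/\delta)$ and $R_0=R-2R_1$. For each $g$, use cocompactness to choose $u,v\in\Gamma_{R_1}$ such that $uo$ and $v^{-1}o$ are at bounded distance from the segments $[o,go]$ and $[o,g^{-1}o]$, respectively. If $g'$ is counted by $\nu(g)$, then these two points are also at bounded distance from $[o,g'o]$ and $[o,g'^{-1}o]$. Therefore
$$
g=umv,\qquad g'=um'v,\qquad m,m'\in\Gamma_{R_0}.
$$
Let $C$ be a large constant. By \eqref{eq:shadow}, for each $g$ at most $C_1=O(1)$ elements $g'$ satisfy $|m^+-m'^+|\le Ce^{-R_0}$. It suffices to count the remaining pairs $(g,g')$.

Fix $m,m',v$, and put $k=mv$ and $k'=m'v$. By \eqref{eq:cosine}, the number $\vartheta=|k^+-k'^+|$ is comparable to $|m^+-m'^+|$. The point $u^-$ is at distance $\gg1$ from $k^+$ and $k'^+$, and the condition $\bigl||g|-|g'|\bigr|\le\delta$ becomes
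$$
2\log\frac{|u^--k^+|}{|u^--k'^+|}=|k'|-|k|+O(\delta).
$$
At distance $\gg1$ from $k^+$ and $k'^+$, the left-hand side is a function of $u^-\in S^d$ with gradient of size $\asymp\vartheta$. Its level sets are round spheres. Hence $u^-$ lies within $O(\delta/\vartheta)$ of a fixed sphere of dimension $d-1$, and \eqref{eq:shadow} leaves $O(\delta^{1-d}/\vartheta)$ choices for $u$.

Since $d\ge2$, dyadic summation in \eqref{eq:shadow} gives $\sum_{m'}|m^+-m'^+|^{-1}\ll e^{dR_0}$ over the remaining $m'$. There are $O(e^{dR_0})$ choices for $m$ and $O(\delta^{-d})$ choices for $v$. The number of pairs is therefore $O(e^{2dR_0}\delta^{1-2d})=O(e^{2dR}\delta^{2d+1})$.
\end{proof}

\section{An incidence estimate}\label{sec:incidence}

The group $\Gamma$ plays no role in this section. Let $T$ be large, let $0<\tau\le1/4$, and put
$$
\lambda=T^\tau,\qquad N=\lambda T,\qquad\delta=N^{-1/D}.
$$
Write points of $\R^D$ as $p=(y,z,r)$ with $y,z\in\R^d$. Let $P\subset\R^D$ be a ball of radius $\asymp1$, and let $kP$ denote its concentric dilates. Let $\cH$ be a finite set. Suppose that each $h\in\cH$ comes with a point $q_h=(a_h,b_h,c_h)\in\R^D$ and a function
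\begin{equation}\label{eq:phase}
F_h(y,z,r)=r+c_h+\log|y-a_h|^2+\log|z-b_h|^2+e_h(y,z)
\end{equation}
on $4P$. We assume that $P$ and all the $q_h$ lie in a fixed bounded set, that $|y-a_h|\asymp|z-b_h|\asymp1$ on $4P$, and that $\|e_h\|_{C^k}\ll_kN^{-1/d}$ for every $k$.

Let $\phi$ be a Schwartz function with $\widehat\phi$ supported in $[1,2]$, and put
$$
f(p)=\sum_{h\in\cH}\phi(TF_h(p)).
$$
A \emph{cell} is a cube of the grid of side $1/T$ which meets $P$. For a cell $I$, write $\|f\|_I=\sup_I|f|$.

\begin{proposition}\label{prop:moments}
There are $\tau=\tau(d)>0$ and a constant $C_0$ such that the following hold.
\begin{enumerate}
\item If the points $q_h$ are $C_0N^{-1/d}$-separated, then $\sum_I\|f\|_I^2\ll T^{D-1}\#\cH$.
\item If the points $q_h$ are $\delta$-separated, then after removing $O(T^D\lambda^{-2})$ cells we have $\sum_I\|f\|_I^4\ll T^D\lambda^{5/2}$.
\end{enumerate}
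\end{proposition}

\subsection{The second moment}\label{subsec:second}

By the Sobolev inequality, for $k=2,4$ we have
\begin{equation}\label{eq:sobolev}
\|f\|_I^k\ll T^D\sum_{|\alpha|\le D}\int_I\bigl|T^{-|\alpha|}\partial^\alpha f\bigr|^k.
\end{equation}
On the cells, each $T^{-|\alpha|}\partial^\alpha f$ is a sum of boundedly many functions of the form
$$
f_1=\sum_{h\in\cH}A_h\,\phi_1(TF_h).
$$
Here $\phi_1$ is $\phi$ or one of its derivatives, and the amplitudes $A_h$ are supported in $2P$ and bounded in every $C^k$ norm. It therefore suffices to estimate integrals of such functions $f_1$.

Write $\nabla F_h=(v_h,1)$ with $v_h(p)\in\R^{2d}$. The map $a\mapsto2(y-a)/|y-a|^2$ is an inversion, and so is bi-Lipschitz in our range. Thus, uniformly in $p$,
\begin{equation}\label{eq:bilip}
(v_h(p),F_h(p))=\Phi_p(q_h)+O(N^{-1/d})
\end{equation}
for a bi-Lipschitz map $\Phi_p$.

\begin{proof}[Proof of Proposition~\ref{prop:moments}(1)]
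We show that $\int|f_1|^2\ll\#\cH/T$. Each diagonal term is $O(1/T)$. For $h\ne h'$, put $G=F_{h'}-F_h$ and $\vartheta=|q_h-q_{h'}|$. Then $T\vartheta\gg T^{3/8}$, the function $G$ does not depend on $r$, and $G/\vartheta$ is bounded in every $C^k$ norm.

Let $C_0$ be large. If $|(a_h,b_h)-(a_{h'},b_{h'})|$ is at most a small multiple of $\vartheta$, then $|G|\gg\vartheta$ everywhere, and the product $\phi_1(TF_h)\overline{\phi_1(TF_{h'})}$ is negligible. Otherwise $|\nabla G|\gg\vartheta$ everywhere. In that case use the coordinates $(y,z,F_h)$ and express $\phi_1(TF_h+TG)$ by Fourier inversion. Since $\widehat\phi_1$ is supported in $[1,2]$, integration by parts in $(y,z)$ shows that the term is negligible.
\end{proof}

In the rest of this section the points $q_h$ are $\delta$-separated. Since $N^{-1/d}\le\delta^2$, formula \eqref{eq:bilip} shows that
\begin{equation}\label{eq:separated}
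\text{for each $p$, the points $(v_h(p),F_h(p))\in\R^D$ are at mutual distance $\gg\delta$.}
\end{equation}
In particular, a bounded set whose $\delta$-neighborhood has volume $V$ contains $O(NV)$ of these points, and $\#\cH\ll N$.

\subsection{Curvature}

For $v=(\xi,\xi')\in\R^d\times\R^d$, define a quadratic form on $\R^d\times\R^d$ by
$$
Q_v(Y,Z)=\tfrac12|\xi|^2|Y|^2-(\xi\cdot Y)^2+\tfrac12|\xi'|^2|Z|^2-(\xi'\cdot Z)^2.
$$
Differentiating \eqref{eq:phase} twice shows that
\begin{equation}\label{eq:hessian}
\operatorname{Hess}_{y,z}F_h=Q_{v_h}+O(N^{-1/d}).
\end{equation}
As $Q_v$ is quadratic in $v$, for real numbers $\alpha_i$ with sum one we have
\begin{equation}\label{eq:variance}
\sum_i\alpha_iQ_{v_i}-Q_{\sum_i\alpha_iv_i}=\sum_{i<j}\alpha_i\alpha_jQ_{v_i-v_j}.
\end{equation}

\begin{lemma}\label{lem:generic}
There is a nonzero polynomial $\mathcal D$ on $(\R^{2d})^3$ with the following property. Let $v_1,v_2,v_3$ lie in a fixed bounded set, and suppose that $|\mathcal D(v_1,v_2,v_3)|\ge\theta$, where $0<\theta\le1$. Then the triangle $v_1v_2v_3$ has area $\gg\theta$. Moreover, there is a two-dimensional subspace $\Pi\subset\R^{2d}$, orthogonal to this triangle, such that the coefficient matrix of the three binary forms $Q_{v_i-v_j}|_\Pi$, $i<j$, in an orthonormal basis of $\Pi$ has determinant of absolute value $\gg\theta$.
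\end{lemma}

\begin{proof}
Put $u=v_1-v_3$ and $u'=v_2-v_3$. Let $M$ be $|u\wedge u'|^2$ times the orthogonal projection onto $\{u,u'\}^\perp$. Its entries are polynomials in $u$ and $u'$. Let $\mathbf e_1,\mathbf e_2\in\R^d$ be orthonormal, and put $b=(\mathbf e_1,-\mathbf e_1)$ and $b'=(2\mathbf e_2,-\mathbf e_2)$. Define $\mathcal D$ as the determinant of the coefficient matrix of the three binary forms
$$
(s,t)\longmapsto Q_{v_i-v_j}(sMb+tMb').
$$
Since $\|M\|\le|u\wedge u'|^2\ll1$, both assertions hold with $\Pi=\operatorname{span}(Mb,Mb')$.

To see that $\mathcal D\ne0$, take $u=(\mathbf e_1,\mathbf e_1)$ and $u'=(\mathbf e_2,2\mathbf e_2)$. These vectors are orthogonal to $b$ and $b'$. At $sb+tb'$, the forms $Q_u$, $Q_{u'}$ and $Q_{u-u'}$ take the values
$$
-s^2+\tfrac52t^2,\qquad\tfrac52s^2-4t^2,\qquad\tfrac32s^2+8st-\tfrac32t^2,
$$
and these are linearly independent.
\end{proof}

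We need two elementary bounds for sublevel sets. If $|G''|\ge b$ on an interval, then the set $\{|G|\le\eps\}$ has length $O(\sqrt{\eps/b})$. The second bound is its analogue in the plane.

\begin{lemma}\label{lem:sublevel}
Let $B$ be a symmetric $2\times2$ matrix with eigenvalues $b_1,b_2$, where $0<|b_2|\le|b_1|$. Let $G$ be a $C^2$ function on a disc, with $\|\operatorname{Hess}G-B\|\le|b_2|/10$ and $|\nabla G|^2\le|b_2|$. For $0<\eps<1/2$, the set $\{|G|\le\eps\}$ has area $O\bigl(|\det B|^{-1/2}\eps\log(1/\eps)\bigr)$.
\end{lemma}

\begin{proof}
Make a linear change of variables, with determinant $|\det B|^{1/2}$, which turns $B$ into $\operatorname{diag}(\pm1,\pm1)$. The domain remains convex, the Hessian is within $1/10$ of this matrix, and $|\nabla G|\le1$. In particular, $\nabla G$ is bi-Lipschitz, so the set where $|\nabla G|\le\sqrt\eps$ has area $O(\eps)$.

The set where $|\nabla G|\asymp\varrho$ has diameter $O(\varrho)$, and at each of its points $|\partial_iG|\gg\varrho$ for some $i$. On a line in the $i$th direction, $\partial_iG$ is monotone. Hence the points of the line with $|\partial_iG|\gg\varrho$ and $|G|\le\eps$ have total length $O(\eps/\varrho)$. Each dyadic value $\varrho\in[\sqrt\eps,1]$ thus contributes area $O(\eps)$.
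\end{proof}

\subsection{Transversal and tangential intersections}

For a tuple $\bh=(h_1,\ldots,h_k)$ of distinct elements of $\cH$, we abbreviate $F_i=F_{h_i}$ and $v_i=v_{h_i}$, and put
$$
\Omega_\bh(\eps)=\{p\in3P\mid |F_i(p)|\le\eps\text{ for all }i\},\qquad
J_\bh=|\nabla F_1\wedge\cdots\wedge\nabla F_k|.
$$
The function $J_\bh$ is comparable to the $(k-1)$-dimensional volume of the simplex $v_1\cdots v_k$. Let $c>0$ be a small constant, let $J=J_\bh(p_0)$, and let $\varrho\le cJ$. Then
\begin{equation}\label{eq:volume}
\vol\{p\in B(p_0,\varrho)\mid |F_i(p)|\le\eps\text{ for all }i\}\ll\eps^k\varrho^{D-k}/J.
\end{equation}
The reverse inequality also holds if $p_0\in\Omega_\bh(\eps)$ and $\eps\le cJ\varrho$. To see this, slice the ball parallel to the span of the vectors $\nabla F_i(p_0)$. The singular values of the differential of $(F_1,\ldots,F_k)$ at $p_0$ are $\gg J$. So this map is injective on each slice, with Jacobian $\asymp J$. Under the additional hypotheses, the image of each slice passing within $\varrho/2$ of $p_0$ contains $[-\eps,\eps]^k$.

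We call a pair \emph{$\theta$-generic} at $p$ if $|v_1-v_2|\ge\theta$ at $p$. A triple is \emph{$\theta$-generic} at $p$ if $|\mathcal D(v_1,v_2,v_3)|\ge\theta$ at $p$ for every ordering. A single element is always $\theta$-generic. In the next two lemmas we assume that
$$
T^{-1}\le\eps\le T^{-1/2},\qquad T^{-c_0}\le\sigma,\theta\le1,
$$
where $c_0=c_0(d)>0$ is sufficiently small. Note that $T^{-1/4}\le\delta\le T^{-1/D}$.

\begin{lemma}\label{lem:transversal}
Let $k\le4$, let $Z\subset(\R^{2d})^k$ be bounded, and let $Z^\sigma$ be its $\sigma$-neighborhood. Summing over $k$-tuples, we have
$$
\sum_\bh\vol\{p\in\Omega_\bh(\eps)\mid J_\bh\ge\sigma,\ (v_1,\ldots,v_k)\in Z\}\ll(N\eps)^k\vol(Z^\sigma).
$$
\end{lemma}

\begin{proof}
Put $\varrho=c\sigma$ and $\eps'=c^2\sigma^2$, so that $\eps'\ge\delta\ge\eps$. Cover the set belonging to $\bh$ by balls of radius $\varrho$, centered in it and with bounded overlap. Apply \eqref{eq:volume} with $\eps$ and its reverse with $\eps'$. The volume of the set is then at most a constant times
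$$
(\eps/\eps')^k\vol\{p\in4P\mid |F_i(p)|\le\eps'\text{ for all }i,\ (v_1,\ldots,v_k)\in Z^{\sigma/2}\}.
$$
By \eqref{eq:separated}, each point $p$ belongs to the latter set for $O\bigl((N\eps')^k\vol(Z^\sigma)\bigr)$ tuples. Integration over $p$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $k\in\{1,2,3\}$. For a $(k+1)$-tuple $\bh$, let $\Omega'_\bh$ be the set of $p\in\Omega_\bh(\eps)$ at which $J_\bh\le\sigma$ and every $k$ elements of $\bh$ are $\theta$-generic. There is $C=C(d)\ge1$ such that
$$
\sum_\bh\vol(\Omega'_\bh)\ll\theta^{-C}(N\eps)^{k+1}\bigl(\sigma+T^{-1/10}\bigr).
$$
\end{lemma}

\begin{proof}
In this proof, $A\lesssim B$ means that $A\ll\theta^{-C'}B$ for some $C'=C'(d)$. Since $c_0$ is small, $\delta$ is much smaller than every power of $\theta$ that occurs.

Fix $h_1,\ldots,h_k$, and let $h$ be the last element of $\bh$. It suffices to show that the sum over $h$ is $\lesssim N\eps^{k+1}(\sigma+T^{-1/10})$. Let $\Omega$ be the set of points of $\Omega_{(h_1,\ldots,h_k)}(\eps)$ at which $(h_1,\ldots,h_k)$ is $\theta$-generic. On this set $J_{(h_1,\ldots,h_k)}\gtrsim1$. By the implicit function theorem, for $\eps\le\varrho\le1$ the set $\Omega$ is covered by $\lesssim\varrho^{k-D}$ balls of radius $\varrho$ centered in $\Omega$.

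\smallskip
\emph{Step 1: the part where $J_\bh\ge c\delta$.} Consider the points of $\Omega'_\bh$ with $J_\bh\asymp\varrho$, where $c\delta\le\varrho\le\sigma$. Cover $\Omega$ by balls whose radius is a small multiple of $\varrho$. Suppose that a ball with center $p_0$ contains such a point. Then $|F_h(p_0)|\ll\varrho$, and $v_h(p_0)$ is at distance $\lesssim\varrho$ from the affine hull of $v_1(p_0),\ldots,v_k(p_0)$. By \eqref{eq:separated}, this happens for $\lesssim N\varrho^{D-k+1}$ elements $h$. By \eqref{eq:volume}, each of them contributes $O(\eps^{k+1}\varrho^{D-k-2})$ in the ball. The total is
$$
\lesssim\varrho^{k-D}\cdot N\varrho^{D-k+1}\cdot\eps^{k+1}\varrho^{D-k-2}=N\eps^{k+1}\varrho^{D-k-1}.
$$
Since $D-k-1\ge1$, summation over dyadic $\varrho$ gives $\lesssim N\eps^{k+1}\sigma$.

If $k=1$, then $J_\bh\gg\delta$ on $\Omega_\bh(\eps)$ by \eqref{eq:separated}, and the proof is complete. From now on $k\ge2$, and we consider only points with $J_\bh<c\delta$.

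\smallskip
\emph{Step 2: the Hessian.} Cover $\Omega$ by $\lesssim\delta^{k-D}$ balls of radius $\delta$. Fix one of them, with center $p_0$, and evaluate the vectors $v_i$ and $v_h$ at $p_0$. If $h$ contributes in this ball, then
$$
|F_h(p_0)|\ll\delta,\qquad\Bigl|v_h-\sum_i\alpha_iv_i\Bigr|\lesssim\delta
$$
for some $\alpha=(\alpha_1,\ldots,\alpha_k)$ with sum one. We have $1\lesssim|\alpha_i|\lesssim1$, because the simplex obtained by replacing $v_i$ with $v_h$ also has volume $\gtrsim1$. By \eqref{eq:separated},
\begin{equation}\label{eq:alpha}
\text{each ball of radius $\delta$ contains the vectors $\alpha$ of $\lesssim1$ elements $h$.}
\end{equation}

Let $E\subset\R^{2d}$ be the orthogonal complement of the vectors $v_i-v_j$. It has dimension $D-k$. Let $\zeta$ be the orthogonal projection of $(y,z)$ to $E$. Then $(F_1,\ldots,F_k,\zeta)$ is a coordinate system near $p_0$, and both this chart and its inverse have $C^2$ norm $\lesssim1$. We work in the box $|F_i|\le\eps$, $|\zeta-\zeta(p_0)|\le\delta$.

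When $F_1,\ldots,F_k$ are fixed, $-F_h$ differs by a constant from $G=\sum_i\alpha_iF_i-F_h$. The function $G$ depends only on $(y,z)$, and $|\nabla G|\lesssim\delta$ on the box. The derivative of $(y,z)$ with respect to $\zeta$ differs by $\lesssim\delta$ from the inclusion of $E$. Hence \eqref{eq:hessian}, \eqref{eq:variance} and the chain rule give
\begin{equation}\label{eq:B}
|\nabla_\zeta F_h|\lesssim\delta,\qquad
\|\operatorname{Hess}_\zeta F_h+B_\alpha\|\lesssim\delta,\qquad
B_\alpha=\sum_{i<j}\alpha_i\alpha_j\,Q_{v_i-v_j}|_E,
\end{equation}
throughout the box.

We claim that $\|B_\alpha\|\gtrsim1$. For $k=3$ this follows from Lemma~\ref{lem:generic}. For $k=2$, write $v_1-v_2=(\xi,\xi')$ and assume by symmetry that $|\xi|\ge|\xi'|$. Since $d\ge2$, there is a unit vector $Y\perp\xi$. Then $(Y,0)\in E$ and $Q_{v_1-v_2}(Y,0)=|\xi|^2/2\gtrsim1$.

Thus $F_h$ has second derivative $\gtrsim1$ in absolute value along a fixed direction in $E$. Each $h$ therefore contributes
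\begin{equation}\label{eq:rank1}
\lesssim\eps^{k+1/2}\delta^{D-k-1}
\end{equation}
in the ball. Suppose that we apply \eqref{eq:rank1} to $\lesssim1/\delta$ elements $h$ in every ball. Since $D\ge5$, $N\ge T$ and $\eps\ge1/T$, their total contribution is
\begin{equation}\label{eq:rank1total}
\lesssim\eps^{k+1/2}\delta^{-2}=N\eps^{k+1}\cdot\eps^{-1/2}N^{2/D-1}\le N\eps^{k+1}T^{-1/10}.
\end{equation}
For $k=2$, the vector $\alpha$ lies on a line. By \eqref{eq:alpha} there are then $\lesssim1/\delta$ elements in each ball, and the proof is complete.

\smallskip
\emph{Step 3: the case $k=3$.} Let $\Pi\subset E$ be the plane from Lemma~\ref{lem:generic}, and put $\mu(\alpha)=|\det(B_\alpha|_\Pi)|$. The three forms $Q_{v_i-v_j}|_\Pi$ are a basis of the space of binary quadratic forms, and
$$
[\alpha_2\alpha_3:\alpha_1\alpha_3:\alpha_1\alpha_2]=[\alpha_1^{-1}:\alpha_2^{-1}:\alpha_3^{-1}].
$$
Hence $1\lesssim\|B_\alpha|_\Pi\|\lesssim1$, and the map from $\alpha$ to the projective class of $B_\alpha|_\Pi$ is bi-Lipschitz, with constants $\lesssim1$. In the projective plane of binary forms, the determinant vanishes to first order along a smooth conic. So for $\mu\ge\delta$, the set of $\alpha$ with $\mu(\alpha)\le\mu$ is covered by $\lesssim\mu\delta^{-2}$ balls of radius $\delta$. By \eqref{eq:alpha}, it corresponds to $\lesssim\mu\delta^{-2}$ elements $h$.

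Put $\mu_0=C''\theta^{-C'}\delta$, where $C'=C'(d)$ and the constant $C''$ are large. There are $\lesssim1/\delta$ elements with $\mu(\alpha)\le\mu_0$, and \eqref{eq:rank1total} applies to them.

Suppose that $\mu(\alpha)\asymp\mu\ge\mu_0$. By \eqref{eq:B}, Lemma~\ref{lem:sublevel} applies to $F_h$ on every slice of the box parallel to $\Pi$. So $h$ contributes $\lesssim\eps^4\mu^{-1/2}\delta^{D-5}\log T$ in the ball. The total for this value of $\mu$ is
$$
\lesssim\delta^{3-D}\cdot\mu\delta^{-2}\cdot\eps^4\mu^{-1/2}\delta^{D-5}\log T
=N\eps^4\mu^{1/2}N^{4/D-1}\log T.
$$
The sum over dyadic $\mu\lesssim1$ is $\lesssim N\eps^4T^{-1/5}\log T$, which finishes the proof.
\end{proof}

\subsection{The fourth moment}

\begin{proof}[Proof of Proposition~\ref{prop:moments}(2)]
Since $\mathcal D$ is a nonzero polynomial, there is $c_1=c_1(d)\in(0,1]$ such that $\{|\mathcal D|\le\theta\}$ has volume $O(\theta^{c_1})$ in any bounded set. With $C$ as in Lemma~\ref{lem:tangent}, put
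$$
\eps=\lambda^{1/4}/T,\qquad\eps_1=\lambda^3/T,\qquad\rho=\lambda^{-2},\qquad
\theta=\lambda^{-14/c_1},\qquad\sigma=\theta^C\lambda^{-14}.
$$
We now fix $\tau=\tau(d)>0$ so small that $\sigma\ge\max\{T^{-c_0},T^{-1/10}\}$.

\smallskip
\emph{Step 1: the exceptional cells.} Let $\cB(\eps',\theta')$ be the set of points $p$ which lie in $\Omega_\bh(\eps')$ for some pair or triple $\bh$ that is not $\theta'$-generic at $p$. We claim that
\begin{equation}\label{eq:bad}
\vol\cB(\eps',2\theta)\ll\lambda^{-2}\qquad\text{for }\eps'\asymp\eps_1.
\end{equation}
Here $N\eps'\asymp\lambda^4$. By Lemma~\ref{lem:tangent} with $k=1$, where genericity is no restriction, the pairs contribute $O(\lambda^8\theta)$. It remains to consider triples all of whose pairs are $2\theta$-generic. Those with $J_\bh\le\sigma$ contribute $O(\lambda^{12}\theta^{-C}\sigma)$, by Lemma~\ref{lem:tangent} with $k=2$. The others contribute $O(\lambda^{12}\theta^{c_1})$, by Lemma~\ref{lem:transversal}. This proves \eqref{eq:bad}.

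Choose a smooth function $\chi$ with values in $[0,1]$ which vanishes on $\cB(\eps,\theta)$, equals one outside the $\eps_1$-neighborhood of this set, and satisfies $\partial^\alpha\chi\ll_\alpha\eps_1^{-|\alpha|}$. Every cell on which $\chi$ is not identically one lies in a set of the form \eqref{eq:bad}. We remove these $O(T^D\lambda^{-2})$ cells. By \eqref{eq:sobolev}, it remains to prove that
\begin{equation}\label{eq:fourth}
\int\chi\,|f_1|^4\ll\lambda^{5/2}
\end{equation}
for the functions $f_1$ of Section~\ref{subsec:second}.

\smallskip
\emph{Step 2: nonresonant terms.} Expand $|f_1|^4=f_1^2\bar f_1^{\,2}$ as a sum over $h_1,\ldots,h_4\in\cH$, now allowing repetitions. By Fourier inversion, each term is a superposition of integrals with phase $T\Theta_t$, where
$$
\Theta_t=t_1F_1+t_2F_2-t_3F_3-t_4F_4,\qquad t\in[1,2]^4.
$$
The function $R(p)=\min_t|\nabla\Theta_t(p)|$ is Lipschitz. Split the term by a partition of unity, smooth at scale $\rho$, into a part supported in $\{R\ge\rho\}$ and a part supported in $\{R\le2\rho\}$. In the first part, each integration by parts gains a factor
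$$
O\bigl((T\rho\eps_1)^{-1}+(T\rho^2)^{-1}\bigr)=O(\lambda^{-1}).
$$
That part is therefore negligible. Since $\phi_1$ decays rapidly, the second part is bounded, up to a negligible error, by a constant times
\begin{equation}\label{eq:resonant}
\vol\{p\in2P\mid\chi(p)\ne0,\ R(p)\le2\rho,\ |F_i(p)|\le\eps\text{ for all }i\}.
\end{equation}

\smallskip
\emph{Step 3: resonant terms.} Let $\bh$ be the tuple of distinct elements among $h_1,\ldots,h_4$, and let $k$ be their number. Each $\bh$ arises from boundedly many terms. At a point of the set in \eqref{eq:resonant}, all pairs and triples in $\bh$ are $\theta$-generic, because $\chi(p)\ne0$. In particular, $J_\bh\ge\sigma$ there if $k\le3$.

By Lemma~\ref{lem:transversal}, the terms with $k\le2$ contribute $O((N\eps)^2)=O(\lambda^{5/2})$.

Let $k\ge3$. Then some element occurs exactly once among $h_1,\ldots,h_4$. Recall that $\nabla F_i=(v_i,1)$. The inequality $R\le2\rho$ shows that the vector $v_i$ of this element is within $O(\rho)$ of an affine combination, with bounded coefficients, of the other $k-1$ vectors. The set $Z$ of such $k$-tuples of vectors satisfies
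$$
\vol(Z^\sigma)\ll\rho^{2d-k+2}\le\rho^2.
$$
By Lemma~\ref{lem:transversal}, the points with $J_\bh\ge\sigma$ contribute $O((N\eps)^4\rho^2)=O(\lambda)$. Points with $J_\bh<\sigma$ occur only for $k=4$. By Lemma~\ref{lem:tangent}, they contribute $O(\theta^{-C}\lambda^5\sigma)=O(1)$. This proves \eqref{eq:fourth}.
\end{proof}

\section{Proofs of Theorems \ref{thm:spectral} and \ref{thm:main}}\label{sec:proof}

We keep the notation $\tau,\lambda,N,\delta$ of Section~\ref{sec:incidence}. Let $T$ be large, and let $T^{2n-\eta_0}\le e^{dL}\le T^{2n+\eta_0}$, where the small number $\eta_0$ will be chosen at the end. Applying \eqref{eq:classical} to intervals of length $1/T$ gives
\begin{equation}\label{eq:trivial}
\sum_{[\gamma]:\ \ell(\gamma)=L+O(1)}\frac{\ell_0(\gamma)}{(1+T|\ell(\gamma)-L|)^2}\ll T^{D+\eta_0}.
\end{equation}

\subsection{Cutting closed geodesics}

Define $\phi$ by $\widehat\phi=w$. The Fourier transform of $T\phi(T(u-L))$ is $w(t/T)e^{itL}$. Multiply the former function by a fixed smooth cutoff in $u-L$, supported in $[-1,1]$ and equal to one near zero, and extend the result to an even function $\psi$.

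For $t\ge0$, the difference $\widehat\psi(t)-w(t/T)e^{itL}$ is $O_A(T^{-A}(1+t)^{-A})$. At the imaginary $t_j$ the value of $\widehat\psi$ is negligible, because all moments of $\phi$ vanish. By \eqref{eq:selberg} and \eqref{eq:trivial},
\begin{equation}\label{eq:geometric}
\begin{gathered}
S_w(T,L)=Te^{-dL/2}\bigl(\Sigma+O(T^{D-1+\eta_0})\bigr),\\
\Sigma=\sum_{[\gamma]:\ |\ell(\gamma)-L|\le1}\ell_0(\gamma)\,\phi\bigl(T(\ell(\gamma)-L)\bigr).
\end{gathered}
\end{equation}

Write $L=L_1+L_2$, where $e^{dL_2}=N$. Then
\begin{equation}\label{eq:L1}
e^{dL_1}\le T^{D+\eta_0}/\lambda,\qquad e^{L_1}\ge T^{2+1/(2d)}.
\end{equation}
Choose a compactly supported Lipschitz function $\chi_0\ge0$ on $\HH^n$ whose $\Gamma$-translates have sum one. Let $u\mapsto z_\gamma(u)$ be the axis of $\gamma$, with unit speed in the direction of translation. The sum of the integrals $\int\chi_0(z_\gamma(u))\,du$ over a conjugacy class is $\ell_0(\gamma)$. Insert the identity $\sum_{g\in\Gamma}\chi_0(g^{-1}z_\gamma(u+L_1))=1$ and write $\gamma=gh$. We obtain
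$$
\Sigma=\sum_{g,h\in\Gamma:\ |\ell(gh)-L|\le1}W(g,h)\,\phi\bigl(T(\ell(gh)-L)\bigr),
$$
where
$$
W(g,h)=\int\chi_0(z_{gh}(u))\,\chi_0\bigl(g^{-1}z_{gh}(u+L_1)\bigr)\,du.
$$
In a nonzero term, the points $o$, $go$, $gho$ and $ghgo$ lie in this order at bounded distance from the axis of $gh$. Hence
\begin{equation}\label{eq:admissible}
g\in\Gamma_{L_1},\qquad h\in\Gamma_{L_2},\qquad|g^+-h^-|\gg1,\qquad|g^--h^+|\gg1.
\end{equation}

Conversely, let $(g,h)$ satisfy \eqref{eq:admissible}. Then $\ell(gh)=L+O(1)$. Up to errors $O(e^{-L_2})$, the axis of $gh$ has endpoints $h^-,g^+$, and its image under $g^{-1}$ has endpoints $g^-,h^+$. Up to the same error, the projections of $o$ and $go$ to the axis are at distance
$$
|g|+\log\bigl(|g^+-h^-|\,|g^--h^+|/4\bigr).
$$
These data determine $W(g,h)$. So, up to $O(e^{-L_2})$, the weight $W(g,h)$ is a bounded Lipschitz function of the Cartan coordinates of $g$ and $h$.

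Each $\gamma$ has $O(1)$ factorizations satisfying \eqref{eq:admissible}. Each conjugacy class has $O(\ell_0(\gamma))$ elements whose axis passes at bounded distance from $o$. Thus \eqref{eq:trivial} gives
\begin{equation}\label{eq:trivialpairs}
\sum_{(g,h)\text{ as in }\eqref{eq:admissible}}\bigl(1+T|\ell(gh)-L|\bigr)^{-2}\ll T^{D+\eta_0}.
\end{equation}

Put $\kappa=\lambda^{-1/(24(2D+1))}$, so that $\kappa\ge e^{-L_2}$. Divide each of $\Gamma_{L_1}$ and $\Gamma_{L_2}$ into $O(\kappa^{-D})$ classes on which the Cartan coordinates vary by at most $\kappa$. Consider the products $\cG\times\cH$ of two classes which contain a nonzero term of $\Sigma$. All pairs in such a product satisfy \eqref{eq:admissible}, and $W$ varies on it by $O(\kappa)$. The terms with $|\ell(gh)-L|>1$ are negligible. By \eqref{eq:trivialpairs},
\begin{equation}\label{eq:bilinear}
\Sigma\ll\kappa T^{D+\eta_0}+\kappa^{-2D}\max_{\cG,\cH}\Bigl|\sum_{g\in\cG}\sum_{h\in\cH}\phi\bigl(T(\ell(gh)-L)\bigr)\Bigr|.
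\end{equation}

\subsection{Level sets of the trace}

Fix one product $\cG\times\cH$. In the hyperboloid model, $\tr(gh)=e^{\ell(gh)}+O(1)$. Applying \eqref{eq:rankone} to $g$, we find that
$$
\ell(gh)=|g|+\log\langle\tilde g^-,h\tilde g^+\rangle+O(e^{-L_1}).
$$
Now apply \eqref{eq:rankone} to $h$. For $\xi$ at distance $\gg1$ from $h^-$ and $\xi'$ at distance $\gg1$ from $h^+$, it gives
$$
\log\langle\tilde\xi',h\tilde\xi\rangle=|h|+\log\frac{|\xi-h^-|^2}4+\log\frac{|\xi'-h^+|^2}4+O(e^{-L_2}).
$$
The last error is $O(e^{-L_2})=O(N^{-1/d})$ in every $C^k$ norm, as a function of $(\xi,\xi')$.

Choose a stereographic projection whose pole is at distance $\gg1$ from all the points $g^+$ and $h^-$, and denote their images by $y_g$ and $a_h$. In the same way, project $g^-$ and $h^+$ to points $z_g$ and $b_h$. Then
$$
\frac{|g^+-h^-|^2}4=\frac{|y_g-a_h|^2}{(1+|y_g|^2)(1+|a_h|^2)},
$$
and similarly for the second pair. Put $p_g=(y_g,z_g,r_g)$ and $q_h=(a_h,b_h,c_h)$, where
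\begin{align*}
r_g&=|g|-L_1-\log(1+|y_g|^2)-\log(1+|z_g|^2),\\
c_h&=|h|-L_2-\log(1+|a_h|^2)-\log(1+|b_h|^2).
\end{align*}
The points $p_g$ and $q_h$ are bi-Lipschitz images of the Cartan coordinates. We obtain
$$
\ell(gh)-L=F_h(p_g)+O(T^{-2}),
$$
where the functions $F_h$ have the form \eqref{eq:phase}. They satisfy the assumptions of Section~\ref{sec:incidence} for a ball $P$ containing all the $p_g$, uniformly in $\cG$ and $\cH$.

For $\cH'\subset\cH$, put $f_{\cH'}=\sum_{h\in\cH'}\phi(TF_h)$. By \eqref{eq:trivialpairs}, the double sum in \eqref{eq:bilinear} equals
\begin{equation}\label{eq:sample}
\sum_{g\in\cG}f_\cH(p_g)+O(T^{D-1+\eta_0}).
\end{equation}

\begin{proposition}\label{prop:bilinear}
We have $\sum_{g\in\cG}|f_\cH(p_g)|\ll T^{D+\eta_0}\lambda^{-1/24}$.
\end{proposition}

\begin{proof}
By \eqref{eq:shadow}, the set $\cH$ is a union of boundedly many subsets on which the points $q_h$ are $C_0N^{-1/d}$-separated. Proposition~\ref{prop:moments}(1) therefore gives
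\begin{equation}\label{eq:L2}
\sum_I\|f_{\cH'}\|_I^2\ll T^{D-1}\#\cH'\ll T^D\lambda\qquad(\cH'\subset\cH).
\end{equation}
Let $n_I$ be the number of $g\in\cG$ with $p_g\in I$. We must estimate $\sum_In_I\|f_\cH\|_I$.

Apply Lemma~\ref{lem:spacing} with $R=L_1$ at scale $\asymp1/T$, which is allowed by \eqref{eq:L1}. It gives
$$
\sum_{n_I>2C_1}n_I^2\ll e^{2dL_1}T^{-D}\le T^{D+2\eta_0}\lambda^{-2}.
$$
By the Cauchy--Schwarz inequality and \eqref{eq:L2}, these cells contribute $O(T^{D+\eta_0}\lambda^{-1/2})$. Let $\mathcal I$ be the set of cells with $1\le n_I\le2C_1$. Then $\#\mathcal I\ll T^{D+\eta_0}/\lambda$, and it remains to estimate $\sum_{I\in\mathcal I}\|f_\cH\|_I$.

Put $K=\lambda^{1/12}$, and divide $\R^D$ into cubes of side $\delta$. Let $\cH_0$ be the set of $h$ for which $q_h$ lies in a cube containing more than $K$ of these points. Lemma~\ref{lem:spacing}, now with $R=L_2$ at scale $\asymp\delta$, gives $\#\cH_0\ll N^2\delta^D/K=N/K$. By \eqref{eq:L2},
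$$
\sum_{I\in\mathcal I}\|f_{\cH_0}\|_I\ll(\#\mathcal I)^{1/2}(T^D\lambda/K)^{1/2}\ll T^{D+\eta_0}K^{-1/2}.
$$

The set $\cH\setminus\cH_0$ is a disjoint union of $O(K)$ subsets $\cH'$ on which the $q_h$ are $\delta$-separated. Apply Proposition~\ref{prop:moments}(2) to each of them. Use \eqref{eq:L2} on the removed cells and H\"older's inequality on the others. This gives
$$
\sum_{I\in\mathcal I}\|f_{\cH'}\|_I
\ll(T^D\lambda^{-2})^{1/2}(T^D\lambda)^{1/2}+(\#\mathcal I)^{3/4}(T^D\lambda^{5/2})^{1/4}
\ll T^{D+\eta_0}\lambda^{-1/8}.
$$
Since $K^{-1/2}=K\lambda^{-1/8}=\lambda^{-1/24}$, the proposition follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
We chose $\kappa$ so that $\kappa^{-2D}\lambda^{-1/24}=\kappa$. Thus \eqref{eq:bilinear}, \eqref{eq:sample} and Proposition~\ref{prop:bilinear} give $\Sigma\ll\kappa T^{D+\eta_0}$. Since $D+1=2n$, formula \eqref{eq:geometric} yields
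$$
S_w(T,L)\ll\kappa\,T^{n+2\eta_0}.
$$
The theorem follows with $\eta_0=\tau/(72(2D+1))$, for which $\kappa=T^{-3\eta_0}$. Only finitely many derivatives of $w$ enter the estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $T_0=x^{d/(2n)}$, so that $x^{d/2}T_0^{n-1}=x^d/T_0$. Let $b=\eta_0/(10n)$, and apply Lemma~\ref{lem:explicit} with $T_1=T_0^{1+b}$ and $A$ large in terms of $n$. The first two terms in the lemma are $O(x^dT_0^{-1-b})$. The bound $S_w\ll T^n$ gives the same estimate for the parts of the sum with $T\le T_0^{1-b}$ and with $T\ge T_0^{1+2b}$.

In the remaining range, Theorem~\ref{thm:spectral} applies once $x$ is large. This range contributes
$$
O\bigl(x^{d/2}T_0^{(1+2b)(n-1-\eta_0)}\bigr)=O\bigl(x^dT_0^{-1+2nb-\eta_0}\bigr)=O\bigl(x^dT_0^{-1-b}\bigr).
$$
The theorem follows with $\eta=bd/(2n)$.
\end{proof}

\section{Gaps between lengths and traces}\label{sec:gaps}

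\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Let $e^{-\beta L}\le\Delta\le1$. By Theorem~\ref{thm:main},
$$
\Psi_\Gamma(e^{L+\Delta})-\Psi_\Gamma(e^L)
=\sum_{d/2<s_j\le d}\int_L^{L+\Delta}e^{s_ju}\,du+O\bigl(e^{(d-\beta-\eta/2)L}\bigr).
$$
The term with $s_j=d$ occurs once and has size $\asymp\Delta e^{dL}$. All other terms on the right are $o(\Delta e^{dL})$. On the left, the nonprimitive classes contribute $O(Le^{dL/2})=o(\Delta e^{dL})$, and each primitive class has weight $L+O(1)$. This proves (1).

Assertion (2) follows by applying (1) with $\Delta=e^{-\beta L}$, first to the interval starting at $\ell$ and then to an interval containing $\ell$.

For (3), take traces of lifts to $\mathrm{SL}_2(\C)$, so that $|\tr\gamma|=e^{\ell(\gamma)/2}+O(e^{-\ell(\gamma)/2})$. Here $\beta=1/3+\eta/2$. Apply (1) with $e^{L/2}=R+1$ and $\Delta=e^{-\beta L}$. We obtain an element $\gamma$ with $R\le|\tr\gamma|\le R+O(R^{1/3-\eta})$, which proves (3) for large $R$.
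\end{proof}

\end{document}
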